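\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\e}{\mathrm e}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}

\title[Weyl's law for Kramers--Fokker--Planck operators]{Weyl's law for Kramers--Fokker--Planck operators with subquadratic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let
$$
K=v\cdot\nabla_x-\nabla V(x)\cdot\nabla_v+\tfrac12(-\Delta_v+|v|^2-d)
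$$
be the Kramers--Fokker--Planck operator on $L^2(\R^{2d})$, $d\geq1$, where $V$ is a symbol of order $\sigma\in(1,2)$ with $|\nabla V|\asymp|x|^{\sigma-1}$ at infinity. Assume that $V$ is an analytic symbol or, more generally, a Gevrey symbol of index $s<\frac{\sigma}{2(\sigma-1)}$. We prove that for some $\kappa>0$, the number of eigenvalues of $K$ with real part at most $r$ is
$$
\frac{1+O(r^{-\kappa})}{(2\pi)^{2d}}\,
\mathrm{vol}\big\{|\xi|^2+|\eta|^2+|\nabla V(x)|^2+|v|^2\leq 2r\big\},
$$
and that all but a fraction $O(r^{-\kappa})$ of them lie within distance $r^{1-\kappa}$ of the real axis. At the endpoint $s=\frac{\sigma}{2(\sigma-1)}$, which includes analytic symbols of order $\sigma=2$, we determine the growth exponent of the counting function. The main step is to construct an equivalent Hilbert norm in which the drift transfers the dissipation from $v$ to $x$ with the sharp constant.

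\bigskip\noindent
\textbf{Keywords}: Kramers--Fokker--Planck operator, Weyl's law, hypoellipticity, FBI transform, Gevrey class

\medskip\noindent
\textbf{AMS 2020 Mathematics Subject Classification:} Primary: 35P20, 35Q84; Secondary: 35H10, 60H30
\end{abstract}

\maketitle

\section{\bf Introduction}

Let $d\geq1$ and write $\jb x=(1+|x|^2)^{1/2}$. The object of this paper is the Kramers--Fokker--Planck operator
\begin{equation}\label{K}
K:=v\cdot\nabla_x-\nabla V(x)\cdot\nabla_v+\tfrac12\big(-\Delta_v+|v|^2-d\big),\qquad (x,v)\in\R^{2d},
\end{equation}
realized in $L^2(\R^{2d})$ as the closure of its restriction to $C_c^\infty$. Other values of the mass, friction and temperature reduce to \eqref{K} by scaling. The potential $V$ is smooth and real, and for some $\sigma\in(1,2]$, $s\geq1$ and $C_0\geq1$,
\begin{align}
|\partial^\gamma V(x)|&\leq C_0^{|\gamma|}(|\gamma|!)^s\jb x^{\sigma-|\gamma|}&&\text{for }x\in\R^d,\ |\gamma|\geq1,\label{H1}\\
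|\nabla V(x)|&\geq C_0^{-1}|x|^{\sigma-1}&&\text{for }|x|\geq C_0.\label{H2}
\end{align}
The operator $K$ is neither elliptic nor selfadjoint. Its symmetric part acts on $v$ alone, and the dissipation reaches $x$ only through the drift. We show that, for $\sigma<2$ and $s$ not too large, its eigenvalues nevertheless obey the Weyl law of the selfadjoint elliptic operator $\frac12(-\Delta_x-\Delta_v+|\nabla V|^2+|v|^2)$.

Under \eqref{H1} and \eqref{H2}, $K$ has compact resolvent. Let $(\lambda_k)$ be its eigenvalues, repeated according to algebraic multiplicity. They satisfy $\Re\lambda_k\geq0$. Define
\begin{align*}
N(r)&:=\#\{k:\Re\lambda_k\leq r\},\\
\cW(r)&:=(2\pi)^{-2d}\,\mathrm{vol}\big\{(x,v,\xi,\eta)\in\R^{4d}:\ |\xi|^2+|\eta|^2+|\nabla V(x)|^2+|v|^2\leq2r\big\},
\end{align*}
and
$$
s_*:=\frac{\sigma}{2(\sigma-1)},\qquad \alpha:=d(1+s_*)=\frac{3d}2+\frac d{2(\sigma-1)}.
$$
Then $\cW(r)\asymp r^\alpha$ for large $r$, and $s_*>1$ exactly when $\sigma<2$. Our main result reads as follows.

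\begin{theorem}\label{Main}
Assume \eqref{H1} and \eqref{H2}.
\begin{enumerate}[\rm(i)]
\item If $s<s_*$, there is $\kappa>0$ such that, as $r\to\infty$,
\begin{equation}\label{Weyl}
N(r)=\cW(r)+O(r^{\alpha-\kappa})
\end{equation}
and
\begin{equation}\label{Real}
\#\big\{k:\ \Re\lambda_k\leq r,\ |\Im\lambda_k|\geq r^{1-\kappa}\big\}=O(r^{\alpha-\kappa}).
\end{equation}
Consequently, \eqref{Weyl} also holds with $\#\{k:|\lambda_k|\leq r\}$ in place of $N(r)$.
\item If $s=s_*$, then $\log N(r)/\log r\to\alpha$ as $r\to\infty$.
\end{enumerate}
\end{theorem}

For example, $V=\jb x^\sigma/\sigma$ satisfies \eqref{H1} with $s=1$ by Cauchy's estimates. For $1<\sigma<2$ and $m:=d/(2\sigma-2)$ we obtain
$$
N(r)\sim\frac{2^{m-d/2}\,\Gamma(1+m)}{\Gamma(1+d/2)\,\Gamma(1+\alpha)}\,r^\alpha .
$$
This remains true after adding to $V$ any compactly supported function of Gevrey index $s<s_*$, however large. In particular, no convexity is needed.

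The strict inequality in (i) cannot be dropped. Take $d=1$ and $V=x^2/2$, so that $\sigma=2$ and $s=s_*=1$. The eigenvalues are $k\e^{i\pi/3}+l\e^{-i\pi/3}$ with integers $k,l\geq0$ (see \cite{Ri,HeN}). Hence $N(r)\sim2r^2$ while $\cW(r)=r^2/2$, and both \eqref{Weyl} and \eqref{Real} fail. We make no claim for $s>s_*$ or for potentials that are merely smooth.

The interest in the numbers $\lambda_k$ comes from the Langevin equation
\begin{equation}\label{SDE}
\dif X_t=P_t\dif t,\qquad \dif P_t=-\big(\nabla V(X_t)+P_t\big)\dif t+\dif B_t,
\end{equation}
where $B$ is a $d$-dimensional Brownian motion. Its generator is conjugate to $-K$. So $\Re\lambda_k$ and $\Im\lambda_k$ are the relaxation rates and the frequencies of \eqref{SDE}, and \eqref{Real} says that almost all modes decay before they complete one oscillation.

Let us describe what was known. For quadratic $V$ the spectrum is explicit \cite{Ri,HeN,HP}. For general potentials, compactness of the resolvent and the confinement of the spectrum to a cusp are due to H\'erau and Nier \cite{HN}; see also \cite{EH,HeN}. H\'erau, Sj\"ostrand and Stolk \cite{HSS} described the low-lying eigenvalues in the semiclassical limit. Weyl laws for selfadjoint hypoelliptic operators go back to \cite{Me,MS}. The closest work to ours is that of Alphonse, Bouclet and L\'eautaud \cite{ABL}. They construct a short-time parametrix of $\e^{-tK}$ for smooth potentials with bounded derivatives of order at least two. For confining potentials, they deduce bounds on $N(r)$ from estimates of the trace and of the trace norm of $\e^{-tK}$. As they point out, $K$ lies outside the classes for which Weyl asymptotics are available. To our knowledge, the asymptotics of $N(r)$ had not been found for any non-quadratic confining potential.

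The difficulty is the following. The drift converts two derivatives in $v$ into only $2/3$ of a derivative in $x$ \cite{Ho,Bo}. Accordingly, $\e^{-K/r}$ localizes to the region
$$
|v|+|\eta|\lesssim r^{1/2},\qquad |\xi|+|\nabla V(x)|\lesssim r^{3/2}
$$
(see \cite{ABL}), whose volume is of order $r^{d(1+3s_*)}$. This is the exponent that the trace norm sees; for $\sigma=2$ it equals $4d$, whereas $\alpha=2d$. One has to prove that most of this region produces no eigenvalues with real part below $r$.

To this end we change the norm of $L^2$ by a phase space weight of size roughly $\e^{r}$. Exponential weights on the FBI transform side, and their use in counting, go back to Helffer and Sj\"ostrand \cite{HS} and Sj\"ostrand \cite{Sj}. See \cite{GJ,HLSZ} for Gevrey classes and \cite{Wa} for resonances of $K$ at large friction. Our weight is a truncation of $\xi\cdot\eta+\nabla V\cdot v$, the cross term familiar from \cite{HN,HSS}. We use it with coefficient exactly one, which completes the square in the symbol of $K$. To control the variation of $\nabla V$ in the new norm, we expand it to order about $r$ over distances about $r^{1/2}$. This is possible where $|x|\gg r^{s-1/2}$, while the set $\{|\nabla V|^2\leq2r\}$ has radius of order $r^{s_*-1/2}$. That is the origin of the condition $s<s_*$. Nearer the origin we use weaker weights, one for each dyadic shell. Ky Fan's inequality \cite{Fa}, used as in \cite{FLLS}, and a bound of Berezin type \cite{Be} then give the sharp upper bound for $\sum_k(r-\Re\lambda_k)_+$. A matching lower bound for $\tr\e^{-tK}$ comes from \eqref{SDE}.

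Section 2 contains this lower bound and two facts about the FBI transform. The weighted estimate is proved in Section 3, and Theorem \ref{Main} in Section 4.

We write $F:=\nabla V$. Positive constants $C,c$ may vary from line to line and may depend on $V$, $d$ and the fixed exponents. The notation $A\lesssim B$ means $A\leq CB$, and $A\asymp B$ means $A\lesssim B\lesssim A$.

\section{\bf Preliminaries}

\subsection{Estimate of the trace of $\e^{-tK}$}

By \eqref{H1}, the derivatives of $V$ of order at least two are bounded. Under this assumption the following holds \cite[Theorems 1.1 and 1.11]{ABL}. The minimal and maximal realizations of $K$ coincide, $-K$ generates a strongly continuous semigroup, and $F^{\beta_1}v^{\beta_2}\partial_x^{\beta_3}\partial_v^{\beta_4}\e^{-tK}$ is bounded on $L^2$ for all $t>0$ and all multi-indices $\beta_i$.

By \eqref{H2}, $\e^{-tK}$ therefore maps $L^2$ continuously into the Schwartz space $\mathcal S$. So does its adjoint, which is obtained from it by the reflection $v\mapsto-v$. Hence $\e^{-tK}=\e^{-tK/2}\e^{-tK/2}$ has a kernel in $\mathcal S(\R^{4d})$. It is thus of trace class, its trace is the integral of the kernel over the diagonal, and $K$ has compact resolvent. Lidskii's theorem and the spectral mapping theorem for compact semigroups give
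\begin{equation}\label{Lid}
\tr\e^{-tK}=\sum_k\e^{-t\lambda_k},\qquad \Sigma(t):=\sum_k\e^{-t\Re\lambda_k}<\infty .
\end{equation}

Note that $\cW(r)=c_d\int(2r-|F(x)|^2)_+^{3d/2}\dif x$, and put
$$
\Theta(t):=\int_0^\infty\e^{-tr}\dif\cW(r)=(2\pi)^{-d/2}t^{-3d/2}\int_{\R^d}\e^{-t|F(x)|^2/2}\dif x .
$$
The set $\{|F|\leq R\}$ has volume $\asymp R^{d/(\sigma-1)}$ for large $R$. So, for large $r$ and small $t$,
\begin{equation}\label{Vol}
\cW(r)\asymp r^\alpha,\quad \cW'(r)\lesssim r^{\alpha-1},\quad \Theta(t)\asymp t^{-\alpha},\quad |\Theta'(t)|\lesssim t^{-\alpha-1}.
\end{equation}
Lower bounds for the trace also appear in \cite{ABL}. We need one with the exact leading term and a remainder.

\begin{lemma}\label{Trace}
The trace of $\e^{-tK}$ is real, and $\tr\e^{-tK}\geq\Theta(t)-Ct^{1-\alpha}$ for small $t>0$.
\end{lemma}

\begin{proof}
Conjugation by $\e^{-V-|v|^2/2}$ and the reflection $v\mapsto-v$ turn $-K$ into
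$$
\mathscr L=v\cdot\nabla_x-(F+v)\cdot\nabla_v+\tfrac12\Delta_v,
$$
acting in $L^2(\e^{-2V-|v|^2}\dif x\dif v)$. This measure is invariant for \eqref{SDE} and $C_c^\infty$ is a core, so $\e^{t\mathscr L}$ is the transition semigroup of \eqref{SDE}. Its density $p_t(z,z')$, where $z=(x,v)$, is therefore smooth, and $\tr\e^{-tK}=\int p_t(z,z)\dif z$.

Let $(X,P)$ now denote Kolmogorov's process, in which $P$ is a Brownian motion and $\dot X=P$. Its transition density $p^0_t$ is Gaussian \cite{Ko}, and
$$
p^0_t(z,z)=\Big(\frac{\sqrt3}{\pi t^2}\Big)^d\e^{-6|v|^2/t},\qquad \int_{\R^d}p_t^0(z,z)\dif v=(2\pi)^{-d/2}t^{-3d/2}.
$$
The drift in \eqref{SDE} has linear growth. By Girsanov's theorem and It\^o's formula, the law of \eqref{SDE} on $[0,t]$ has the following density with respect to that of $(X,P)$:
\begin{align*}
&\exp\Big(-\int_0^t(F(X_u)+P_u)\cdot\dif P_u-\frac12\int_0^t|F(X_u)+P_u|^2\dif u\Big)\\
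&\qquad=\exp\Big(H(X_0,P_0)-H(X_t,P_t)+\frac{td}2-\int_0^tU(X_u,P_u)\dif u\Big),
\end{align*}
where $H=\frac12|v|^2+F\cdot v+V$ and $U=\frac12|F|^2+\frac12|v|^2-v\cdot(\nabla^2V)v$. Let $\E^{z,z'}$ denote expectation for the Gaussian bridge from $z$ to $z'$. Jensen's inequality gives
$$
p_t(z,z')\geq p^0_t(z,z')\exp\Big(H(z)-H(z')-\int_0^t\E^{z,z'}U(X_u,P_u)\dif u\Big)
$$
for almost every $z'$. Both sides are continuous in $z'$, so we may take $z'=z$.

Under $\E^{z,z}$, the mean of $P_u$ is linear in $v$ and its covariance does not depend on $z$. Brownian scaling gives $\E^{z,z}|P_u|^2\lesssim|v|^2+t$, and hence $\E^{z,z}|X_u-x|^2\lesssim t^2(|v|^2+t)$. Since $|F(X_u)|^2\leq(1+t)|F(x)|^2+Ct^{-1}|X_u-x|^2$ for $t\leq1$, we get
$$
p_t(z,z)\geq p_t^0(z,z)\exp\Big(-\frac{t+t^2}2|F(x)|^2-Ct(|v|^2+t)\Big).
$$
Integration in $z$ yields $\tr\e^{-tK}\geq(1-Ct^2)\Theta(t+t^2)$, and \eqref{Vol} finishes the proof.
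\end{proof}

\subsection{The FBI transform}

For $Y=(y,\eta)\in\R^{2d}$, let
$$
\cB w(Y):=2^{-d/2}\pi^{-3d/4}\int_{\R^d}\e^{i(y-v)\cdot\eta-|y-v|^2/2}w(v)\dif v .
$$
This is an isometry from $L^2(\R^d)$ into $L^2(\R^{2d})$ (see \cite{Ma}). With $\zeta=y-i\eta$,
\begin{equation}\label{Hol}
\cB w=\e^{-|\eta|^2/2}f(\zeta),\qquad f(\zeta)=2^{-d/2}\pi^{-3d/4}\int\e^{-(\zeta-v)\cdot(\zeta-v)/2}w(v)\dif v .
\end{equation}
Since $2|\eta|^2=|Y|^2-\Re(\zeta\cdot\zeta)$, the function $|\cB w|\e^{|Y|^2/4}$ is the modulus of an entire function of $\zeta$. The next lemma is an exact case of the usual quantization--multiplication formula.

\begin{lemma}\label{Toe}
Let $G\in C_c^\infty(\R^{2d};\R)$ and $(w_1,w_2)_G:=\int\cB w_1\overline{\cB w_2}\,\e^{2G}\dif Y$. Put
$$
\hat y:=y-\nabla_yG-i\nabla_\eta G,\qquad \hat\eta:=\eta-\nabla_\eta G+i\nabla_yG .
$$
For $w_1,w_2\in\mathcal S(\R^d)$, the identity $(Ow_1,w_2)_G=\int o\,\cB w_1\overline{\cB w_2}\,\e^{2G}\dif Y$ holds for each of the pairs
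$$
(O,o)=(v_k,\hat y_k),\quad(\partial_{v_k},i\hat\eta_k),\quad\big(-\Delta_v+|v|^2,\ \hat y\cdot\hat y+\hat\eta\cdot\hat\eta-d\big).
$$
\end{lemma}

\begin{proof}
Let $\partial_k:=\partial/\partial\zeta_k=\frac12(\partial_{y_k}+i\partial_{\eta_k})$. In \eqref{Hol}, $v_kw$ corresponds to $\zeta_kf+\partial_kf$, and $\partial_{v_k}w$ to $\partial_kf$. Let $\omega$ be smooth with polynomially bounded derivatives. Since $\partial_k\bar f=0$, integration by parts gives
\begin{align*}
\int\cB(v_kw_1)\overline{\cB w_2}\,\omega&=\int\cB w_1\overline{\cB w_2}\,(y_k-\partial_k)\omega,\\
\int\cB(\partial_{v_k}w_1)\overline{\cB w_2}\,\omega&=i\int\cB w_1\overline{\cB w_2}\,(\eta_k+i\partial_k)\omega .
\end{align*}
Taking $\omega=\e^{2G}$ proves the first two cases. Applying each formula twice, we see that $v_k^2-\partial_{v_k}^2$ corresponds to $\hat y_k^2+\hat\eta_k^2-\partial_k(\hat y_k-i\hat\eta_k)$. As $\hat y_k-i\hat\eta_k=\zeta_k$, the third case follows.
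\end{proof}

\begin{lemma}\label{Sub}
Let $U$ be a function on $\R^{4d}\simeq\C^{2d}$ such that $|U(Z)|\e^{|Z|^2/4}$ is the modulus of an entire function. Let $M\geq1$, and let $\Phi$ be real with $|\nabla^2\Phi|\leq C_1/M$ on the ball $D=\{|Z-Z_0|\leq M\}$. Then, with $C=C(d,C_1)$,
$$
|U\e^\Phi|^2(Z_0)\leq(2\pi)^{-2d}(1+C/M)\int_D|U\e^\Phi|^2\dif Z .
$$
\end{lemma}

\begin{proof}
Let $L$ be the first order Taylor polynomial of $\Phi$ at $Z_0$. Real affine functions are real parts of entire functions, so $|U|^2\e^{2L+|Z-Z_0|^2/2}$ is subharmonic. The mean value inequality on spheres around $Z_0$ gives
$$
\int_D|U\e^\Phi|^2\dif Z\geq|U\e^\Phi|^2(Z_0)\int_{|Z|\leq M}\e^{-(1/2+C_1/M)|Z|^2}\dif Z .
$$
The last integral is at least $(2\pi)^{2d}/(1+C/M)$.
\end{proof}

\section{\bf Transfer of dissipation in a weighted $L^2$-space}

Define the Riesz means
$$
N_1(r):=\int_0^rN=\sum_k(r-\Re\lambda_k)_+,\qquad \cW_1(r):=\int_0^r\cW .
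$$
Theorem \ref{Main} rests on the following one-sided bound.

\begin{theorem}\label{Riesz}
Assume \eqref{H1} and \eqref{H2}. If $s<s_*$, there is $\eps\in(0,1)$ such that
\begin{equation}\label{R1}
N_1(r)\leq\cW_1(r)+C(1+r)^{\alpha+1-\eps},\qquad r\geq0 .
\end{equation}
If $s=s_*$, then $N_1(r)\leq C_\eps(1+r)^{\alpha+1+\eps}$ for every $\eps>0$.
\end{theorem}

In this section $r$ is large. Constants never depend on $r$, nor on the index $j$, the point $a$ or the function $u$ that appear below.

\subsection{The weighted norm}

If $s<s_*$, fix $0<\tau<\min\{s_*-s,(2-\sigma)/2\}$ and put $g_*:=r$. If $s=s_*$, fix any $\tau\in(0,1/2)$ and put $g_*:=r^{1-\tau}$. In both cases let
$$
M:=r^{\tau/(2s+6)},
$$
and let $j_*=O(\log r)$ be the least $j\geq0$ with $2^jr^{3/2-s-\tau}\geq g_*$. For $0\leq j\leq j_*$, set
\begin{gather*}
g_j:=\min\big\{g_*,\max\{1,2^jr^{3/2-s-\tau}\}\big\},\\
\Lambda_j:=\frac{r^{3/2}}{g_j},\qquad J_j:=\lceil M^2g_j\rceil,\qquad \delta_j:=\frac r{M^4g_j},\qquad \ell_j:=\frac{M^3g_j}{\sqrt r}.
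\end{gather*}
We omit the index $j$ when it is fixed. Directly from the definitions, $g_j\leq g_{j+1}\leq2g_j$ and
\begin{equation}\label{P0}
\Lambda\geq\sqrt r,\qquad \delta\ell=\sqrt r/M,\qquad \delta\ell^2=M^2g\asymp J .
\end{equation}
Moreover,
\begin{equation}\label{P1}
J^{s-1}\ell\lesssim M^{-5}2^j,\qquad 2^{j(\sigma-2)}\ell\leq M^{-5}\sqrt r .
\end{equation}
Indeed, either $g=1$ or $g\leq\min\{r,2^jr^{3/2-s-\tau}\}$. In both cases $g^s\leq2^jr^{1/2-\tau}$, which gives the first inequality. As $r^\tau\geq M^8$, the second follows from $2^{j(\sigma-2)}g/r\leq r^{-\tau}$. This is clear if $s=s_*$. If $s<s_*$, it holds because $g/r\leq\min\{1,2^jr^{-1/2}\}\leq(2^jr^{-1/2})^{2-\sigma}$.

Fix $\chi\in C_c^\infty(\R^{2d};[0,1])$, equal to $1$ on the unit ball and supported in the ball of radius $2$. Fix a smooth function $h:[0,\infty)\to[0,1]$ with $h(t)\geq\min\{1,2/t\}$ and $h(t)=4/t$ for $t\geq5$. For $A\in\R^{2d}$, let
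$$
\theta_j(A):=\begin{cases}h(|A|^2/r)&\text{if }s<s_*\text{ and }j=j_*,\\ h(|A|^2/r)\big(1-\chi(A/\Lambda_j)\big)&\text{otherwise.}\end{cases}
$$
For $a,\xi\in\R^d$ and $Y=(y,\eta)\in\R^{2d}$, the weight is
$$
G_j(a,\xi,Y):=\theta_j(A)\,\chi\Big(\frac Y{M\sqrt r}\Big)\,A\cdot Y,\qquad A:=(F(a),\xi).
$$
In both cases $|\nabla_A^k(\theta(A)A)|\lesssim r\Lambda^{-1-k}$ for $k\leq2$. So, regarding $G$ as a function of $(A,Y)$,
\begin{equation}\label{DG}
|\nabla_A^k\nabla_Y^lG|\lesssim Mg\,\Lambda^{-k}(M\sqrt r)^{-l},\qquad k+l\leq2 .
\end{equation}
In particular $|G|\lesssim Mg\leq J/M$.

The weight $G_j$ will be used on the sets
\begin{gather*}
S_j:=\{2^j\leq\jb a<2^{j+1}\},\qquad S_j':=\{2^{j-1}\leq\jb a<2^{j+2}\},\\
S_j'':=\{2^{j-2}\leq\jb a<2^{j+3}\},
\end{gather*}
where the upper bounds are omitted for $j=j_*$. The sets $S_j$ partition $\R^d$. Choose smooth functions $\Psi_j:\R^d\to[0,J_j]$ with
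$$
\Psi_j=0\text{ on }S_j,\qquad \Psi_j=J_j\text{ outside }S_j',\qquad |\nabla^2\Psi_j|\lesssim4^{-j}J_j .
$$

Let $\cT$ be the unitary Fourier transform in $x$ composed with $\cB$ in $v$. It is an isometry from $L^2(\dif x\dif v)$ into $L^2(\dif\xi\dif Y)$. Put
$$
\|w\|_{j,a}^2:=\iint|\cT w|^2\e^{2G_j(a,\xi,Y)}\dif\xi\dif Y,\qquad \varphi_{j,a}(x):=(\delta_j/\pi)^{d/4}\e^{-\delta_j|x-a|^2/2}.
$$
Finally, define $\cU_ju(a,\xi,Y):=\e^{G_j(a,\xi,Y)-\Psi_j(a)}\,\cT(\varphi_{j,a}u)(\xi,Y)$ and
$$
\|u\|_*^2:=\sum_{j=0}^{j_*}\int_{S_j''}\|\varphi_{j,a}u\|_{j,a}^2\,\e^{-2\Psi_j(a)}\dif a=\sum_{j=0}^{j_*}\int_{S_j''\times\R^{3d}}|\cU_ju|^2 .
$$
The corresponding inner products are $(\cdot,\cdot)_{j,a}$ and $(\cdot,\cdot)_*$. Exponentially small errors will be measured by the unweighted quantity
$$
E_j(a):=\big\|\e^{\delta_j|x-a|^2/4}\varphi_{j,a}u\big\|_{L^2}.
$$

\begin{lemma}\label{Norm}
For each large $r$, the norm $\|\cdot\|_*$ is equivalent to the $L^2$-norm. For $u\in L^2$ and $0\leq j\leq j_*$,
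\begin{gather}
\int_{S_j''}E_j(a)^2\dif a\leq\e^{J_j}\|u\|_*^2,\label{Tail}\\
|\cU_ju(a,\xi,Y)|^2\leq(2\pi)^{-2d}(1+C/M)\|u\|_*^2\qquad\text{on }S_j'\times\R^{3d}.\label{Point}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{P0} and \eqref{P1}, $\delta_k^{-1/2}\leq\ell_k\leq2^k$. Hence $\int_{S_k}\varphi_{k,a}(x)^2\dif a\geq c$ for $x\in S_k$. Since $\cT$ is an isometry and $|G_k|\lesssim Mg_k$,
\begin{equation}\label{Loc}
\|u\|^2_{L^2(S_k\times\R^d)}\leq\e^{CMg_k}\|u\|_*^2 .
\end{equation}
The weights are bounded for fixed $r$, so the two norms are equivalent.

Integrating in $a$ first, we find
$$
\int_{S_j''}E_j(a)^2\dif a\lesssim\iint|u|^2\,\e^{-\delta_j\operatorname{dist}(x,S_j'')^2/4}\dif x\dif v .
$$
We split the right side according to $x\in S_k$ and use \eqref{Loc}. If $k\leq j+4$, then $g_k\leq16g_j$. If $k\geq j+5$, then $g_k\leq2^{k-j}g_j$, while
$$
\delta_j\operatorname{dist}(S_k,S_j'')^2\geq\delta_j4^{k-1}\geq4^{k-j-1}M^2g_j .
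$$
So each $k$ contributes at most $\e^{CMg_j}\|u\|_*^2$. There are $O(\log r)$ values of $k$, and \eqref{Tail} follows.

For \eqref{Point} we use the volume-preserving coordinates $Z=(\sqrt\delta\,a,\xi/\sqrt\delta,Y)$. In these coordinates $\cT(\varphi_{j,a}u)$ is, up to a unimodular factor, the FBI transform in all $2d$ variables of a dilate of $u$. It therefore satisfies the hypothesis on $U$ in Lemma \ref{Sub}. On $S_j''$, \eqref{H1} and \eqref{P1} give
$$
|\nabla F|/\Lambda\lesssim\ell^{-1},\qquad |\nabla^2F|/\Lambda\lesssim\ell^{-2}.
$$
By \eqref{DG} and the chain rule, each $Z$-derivative of $G$, up to order two, thus gains one of the factors $(\ell\sqrt\delta)^{-1}$, $\sqrt{\delta/r}$ or $(M\sqrt r)^{-1}$. All three are $\lesssim J^{-1/2}$. Hence
$$
|\nabla_Z^2G|\lesssim Mg/J\leq1/M,\qquad |\nabla_Z^2\Psi|\lesssim4^{-j}J/\delta\lesssim4^{-j}\ell^2\lesssim1/M .
$$
On a $Z$-ball of radius $M$, the point $a$ moves by at most $M/\sqrt\delta\leq\ell\lesssim M^{-5}2^j$. If the centre lies over $S_j'$, the ball therefore lies over $S_j''$. Now apply Lemma \ref{Sub} with $\Phi=G-\Psi$.
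\end{proof}

\subsection{Freezing the force}

In this subsection we fix $j$, $a\in S_j''$ and $0\neq u\in C_c^\infty(\R^{2d})$, and write
$$
w:=\varphi_{j,a}u,\qquad \|\cdot\|_a:=\|\cdot\|_{j,a},\qquad m=m_j(a):=\|w\|_a+\e^{-J}E_j(a).
$$
Since $G$ is large and depends on $\xi$, multiplication by a function of $x$ cannot be estimated pointwise in $\|\cdot\|_a$. The next lemma shows that $w$ still behaves as if it were supported in $\{|x-a|\lesssim\ell\}$.

\begin{lemma}\label{Mom}
For $1\leq|\gamma|\leq J$ we have $\|(x-a)^\gamma w\|_a\leq(C\ell)^{|\gamma|}m$.
\end{lemma}

\begin{proof}
By \eqref{DG}, $\rho:=\sup|\nabla_\xi G|\lesssim Mg/\sqrt r=\ell/M^2$. Multiplication by $\e^{i\beta\cdot x}$ is a translation in $\xi$, so
\begin{equation}\label{Tr}
\|\e^{i\beta\cdot(x-a)}w'\|_a\leq\e^{\rho|\beta|}\|w'\|_a,\qquad \beta\in\R^d,\ w'\in L^2 .
\end{equation}
Fix a unit vector $\nu\in\R^d$ and let
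$$
f(z):=\log\big(\|\e^{z\nu\cdot(x-a)}w\|_a/m\big),\qquad z\in\C .
$$
This function is subharmonic, $f(0)\leq0$, and $f(t+it')\leq f(t)+\rho|t'|$ by \eqref{Tr}. For real $t$,
$$
\|\e^{t\nu\cdot(x-a)}w\|_a\leq\e^{CMg}\sup_{x}\e^{|t||x|-\delta|x|^2/4}\,E_j(a)\leq\e^{2J+t^2/\delta}m .
$$
With $Q:=\sqrt d\,J/\ell$, it follows from \eqref{P0} that $f\leq CJ$ on $[0,2Q]$.

For $t>0$ we apply the Poisson inequality in the strip $\{0<\Re z<2t\}$, in which $f$ grows at most linearly. Seen from $z=t$, each side has harmonic measure $1/2$, and $|\Im z|$ has mean $Ct$ by scaling. Thus $f(t)\leq\frac12f(0)+\frac12f(2t)+C\rho t$, and so
$$
\frac{f(t)}t\leq\frac{f(2t)}{2t}+C\rho .
$$
Doubling $t$ until it lies in $[Q,2Q]$, we obtain
$$
f(t)\leq Ct\big(\ell+\rho\log(\e Q/t)\big),\qquad 0<t\leq Q .
$$
The right side increases with $t$. Let $k=|\gamma|$. For $0\leq t\leq\sqrt d\,k/\ell$ we get
$$
f(t)\leq Ck\big(1+M^{-2}\log(\e J)\big)\leq Ck .
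$$
Since $\nu$ is arbitrary, this and \eqref{Tr} show that $\|\e^{z\cdot(x-a)}w\|_a\leq\e^{Ck}m$ for all $z\in\C^d$ with $\max_i|z_i|\leq k/\ell$. Cauchy's inequality on this polydisc gives
$$
\|(x-a)^\gamma w\|_a\leq\gamma!\,(\ell/k)^k\e^{Ck}m\leq(C\ell)^km.\qedhere
$$
\end{proof}

\begin{lemma}\label{Freeze}
We have $\|\delta(x-a)w\|_a+\|(F(x)-F(a))w\|_a\lesssim M^{-1}\sqrt r\,m$.
\end{lemma}

\begin{proof}
The first term is bounded by Lemma \ref{Mom} and \eqref{P0}. For the second, \eqref{H1} gives
\begin{equation}\label{Tay}
\sum_{|\gamma|=k}\frac{|\partial^\gamma F(x)|}{\gamma!}\leq(Ck^{s-1})^k\jb x^{\sigma-1-k},\qquad k\geq1 .
\end{equation}
Let $R$ be the difference between $F$ and its Taylor polynomial of degree $J-1$ at $a$. Then
$$
|R(x)|\leq\jb a^{\sigma-1}\Big(\frac{CJ^{s-1}|x-a|}{\jb a}\Big)^J,\qquad x\in\R^d .
$$
For $|x-a|\leq\jb a/2$ this is Taylor's formula with \eqref{Tay}. For $|x-a|>\jb a/2$ it follows by bounding separately $|F(x)|\lesssim\jb a^{\sigma-2}|x-a|$ and each term of the polynomial.

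By \eqref{P0}, $\sup_x|x|^J\e^{-\delta|x|^2/4}\leq(J/\delta)^{J/2}\leq(C\ell)^J$. Since $|G|\leq J$ and $E_j(a)\leq\e^Jm$, we get
$$
\|Rw\|_a\leq\e^J\|Rw\|_{L^2}\leq\jb a^{\sigma-1}\big(CJ^{s-1}\ell/\jb a\big)^Jm .
$$
Combining this with Lemma \ref{Mom} and \eqref{Tay},
$$
\|(F-F(a))w\|_a\leq\jb a^{\sigma-1}m\sum_{k=1}^J\Big(\frac{Ck^{s-1}\ell}{\jb a}\Big)^k .
$$
As $\jb a\geq2^{j-2}$, the first inequality in \eqref{P1} gives $CJ^{s-1}\ell/\jb a\leq1/2$. The sum is therefore at most $(C\ell/\jb a)\sum_kk^{s-1}2^{1-k}\lesssim\ell/\jb a$. The second inequality in \eqref{P1} completes the proof.
\end{proof}

Let $b=b_j:=\nabla_YG_j\in\R^{2d}$ and
$$
q_j(a,\xi,Y):=\tfrac12\big(1-\tfrac1M\big)|Y-b|^2+A\cdot b-\tfrac12|b|^2 .
$$
Since $|b|\lesssim\theta|A|$, $\theta\leq1$ and $\theta|A|^2\lesssim r$, we have
\begin{equation}\label{b}
|b|^2+|A\cdot b|\lesssim r .
\end{equation}

\begin{lemma}\label{Form}
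We have
$$
\Re(\varphi_{j,a}Ku,w)_{j,a}\geq\iint q_j|\cT w|^2\e^{2G}\dif\xi\dif Y-\frac{Cr}M\,m^2 .
$$
\end{lemma}

\begin{proof}
Let $K_a$ be the operator \eqref{K} with $\nabla V(x)$ replaced by the constant vector $F(a)$. Then
\begin{equation}\label{Com}
\varphi_{j,a}Ku=K_aw+v\cdot\delta(x-a)w-\nabla_v\cdot\big((F-F(a))w\big).
\end{equation}
We apply Lemma \ref{Toe} for each fixed $\xi$. It shows that $(K_aw,w)_{j,a}$ is the integral of $|\cT w|^2\e^{2G}$ against
$$
i\xi\cdot\hat y-iF(a)\cdot\hat\eta+\tfrac12(\hat y\cdot\hat y+\hat\eta\cdot\hat\eta)-d .
$$
The real part of this function is $A\cdot b+\frac12|Y-b|^2-\frac12|b|^2-d$.

Next, $|\hat y|^2+|\hat\eta|^2=|Y-b|^2+|b|^2$. Put
$$
I:=\iint\big(|Y-b|^2+|b|^2\big)|\cT w|^2\e^{2G}\dif\xi\dif Y .
$$
By Lemma \ref{Toe}, the Cauchy--Schwarz inequality and Lemma \ref{Freeze}, the inner product of the last two terms of \eqref{Com} with $w$ has modulus at most
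$$
\frac{C\sqrt r}M\,m\,I^{1/2}\leq\frac I{2M}+\frac{Cr}M\,m^2 .
$$
The lemma follows from \eqref{b} and $d\leq r/M$.
\end{proof}

\subsection{Proof of Theorem \ref{Riesz}}

We first examine $q_j$. If $|Y|>M\sqrt r$, then $q_j\geq r$ by \eqref{b}. If $|Y|\leq M\sqrt r$, then $b=\theta_jA$, and
\begin{equation}\label{q}
q_j\geq\tfrac12\big(1-\tfrac1M\big)|Y-\theta_jA|^2+\tfrac12\theta_j|A|^2 .
\end{equation}
In particular $q_j\geq0$ everywhere. Note also that $\frac12h(|A|^2/r)|A|^2\geq r$ when $|A|^2\geq2r$, and that $h(|A|^2/r)=1$ otherwise. It follows that
\begin{equation}\label{Bad}
\{q_j<r\}\subset\{|A|\leq2\Lambda_j,\ |Y|\leq C\sqrt r\}.
\end{equation}
Set
$$
I_j:=(2\pi)^{-2d}\int_{S_j'\times\R^{3d}}(r-q_j)_+ .
$$
For $j<j_*$ we have $2^j\Lambda_j\leq r^{s+\tau}$, so \eqref{Bad} gives
\begin{equation}\label{I1}
\sum_{j<j_*}I_j\lesssim r^{1+d(1+s+\tau)}\log r .
\end{equation}
If $s=s_*$, then $\Lambda_{j_*}=r^{1/2+\tau}$, and \eqref{Bad} and \eqref{H2} give
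\begin{equation}\label{I2}
I_{j_*}\lesssim r^{1+d}\Lambda_{j_*}^{d+d/(\sigma-1)}=r^{\alpha+1+2ds_*\tau}.
\end{equation}
If $s<s_*$, then $\theta_{j_*}=1$ on $\{q_{j_*}<r\}$. Using \eqref{q}, and then translating and dilating in $Y$, we obtain
\begin{equation}\label{I3}
\begin{split}
I_{j_*}&\leq(2\pi)^{-2d}\int_{\R^{4d}}\Big(r-\tfrac12\big(1-\tfrac1M\big)|Y-A|^2-\tfrac12|A|^2\Big)_+\\
&=\big(1-\tfrac1M\big)^{-d}\,\cW_1(r).
\end{split}
\end{equation}

Now multiply the inequality of Lemma \ref{Form} by $\e^{-2\Psi_j(a)}$, integrate over $S_j''$ and sum over $j$. By \eqref{Tail} and $J_j\geq M^2$,
$$
\sum_j\int_{S_j''}m_j(a)^2\e^{-2\Psi_j}\dif a\leq2\Big(1+\sum_j\e^{-J_j}\Big)\|u\|_*^2\leq3\|u\|_*^2 .
$$
Since $\Psi_j=J_j$ outside $S_j'$, \eqref{Tail} also gives
$$
\sum_j\int_{(S_j''\setminus S_j')\times\R^{3d}}|\cU_ju|^2\leq\sum_j\e^{CMg_j-J_j}\|u\|_*^2\leq\frac1M\|u\|_*^2 .
$$
We use $q_j\geq r-(r-q_j)_+$ over $S_j'$ and $q_j\geq0$ over $S_j''\setminus S_j'$. With $r':=r(1-C/M)$, the result is
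\begin{equation}\label{Key}
\Re(Ku,u)_*\geq r'\|u\|_*^2-\sum_j\int_{S_j'\times\R^{3d}}(r-q_j)_+|\cU_ju|^2 .
\end{equation}
Both sides are continuous in the graph norm of $K$, because $\|\cdot\|_*$ is equivalent to the $L^2$-norm. So \eqref{Key} holds on the whole domain of $K$.

The sum of the generalized eigenspaces with $\Re\lambda_k\leq r'$ is finite-dimensional and invariant under $K$. By Schur's theorem it has a $(\cdot,\cdot)_*$-orthonormal basis $(u_k)$ in which $K$ is triangular, so that $(Ku_k,u_k)_*=\lambda_k$. Bessel's inequality, applied to the linear functional in \eqref{Point}, gives
$$
\sum_k|\cU_ju_k|^2\leq(2\pi)^{-2d}(1+C/M)\qquad\text{on }S_j'\times\R^{3d}.
$$
Summing \eqref{Key} over this basis, we arrive at
$$
N_1(r')\leq(1+C/M)\sum_{j=0}^{j_*}I_j .
$$

As $r$ varies, $r'$ takes all large values. If $s<s_*$, then \eqref{I1}, \eqref{I3} and \eqref{Vol} yield
$$
N_1(r')\leq\cW_1(r')+Cr^{\alpha+1}/M+Cr^{1+d(1+s+\tau)}\log r .
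$$
This proves \eqref{R1}, since $M$ is a positive power of $r$ and $s+\tau<s_*$. If $s=s_*$, we use \eqref{I2} in place of \eqref{I3} and take $\tau$ arbitrarily small. \qed

\section{\bf Proof of Theorem \ref{Main}}

Both cases use the identities
\begin{equation}\label{Lap}
\Sigma(t)=t^2\int_0^\infty\e^{-tr}N_1(r)\dif r,\qquad \Theta(t)=t^2\int_0^\infty\e^{-tr}\cW_1(r)\dif r,
\end{equation}
together with the following consequence of \eqref{Lid} and Lemma \ref{Trace}: for small $t$,
\begin{equation}\label{Low}
\Sigma(t)\geq\sum_k\e^{-t\Re\lambda_k}\cos(t\Im\lambda_k)\geq\Theta(t)-Ct^{1-\alpha}.
\end{equation}

\subsection{Case: $s<s_*$}

Let $\eps$ and $C$ be as in \eqref{R1}, and put $\kappa:=\eps/3$. The function
$$
D(r):=\cW_1(r)+C(1+r)^{\alpha+1-\eps}-N_1(r)
$$
is nonnegative. By \eqref{Lap} and \eqref{Low}, $\int_0^\infty\e^{-tr}D(r)\dif r\lesssim t^{\eps-\alpha-2}$. Taking $t=1/r$ gives $\int_0^rD\lesssim r^{\alpha+2-\eps}$, and therefore
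$$
\int_0^r(N_1-\cW_1)=O(r^{\alpha+2-\eps}).
$$
We take the forward and backward second differences of this function with step $\mu:=r^{1-\kappa}$. For both signs, this gives
$$
\frac1{\mu^2}\int_0^\mu\!\!\int_0^\mu(N-\cW)\big(r\pm(t_1+t_2)\big)\dif t_1\dif t_2=O(r^{\alpha-\eps+2\kappa})=O(r^{\alpha-\kappa}).
$$
Since $N$ and $\cW$ are nondecreasing,
$$
\cW(r-2\mu)-Cr^{\alpha-\kappa}\leq N(r)\leq\cW(r+2\mu)+Cr^{\alpha-\kappa}.
$$
Now \eqref{Weyl} follows from $\cW'(r)\lesssim r^{\alpha-1}$.

Next, \eqref{R1} and \eqref{Lap} give $\Sigma(t)\leq\Theta(t)+Ct^{\eps-\alpha}$. Comparing with \eqref{Low}, we find
$$
\sum_k\e^{-t\Re\lambda_k}\big(1-\cos(t\Im\lambda_k)\big)\lesssim t^{\eps-\alpha}.
$$
All terms are nonnegative. We average over $t\in[1/r,2/r]$ and use the bound $\int_1^2(1-\cos\beta t)\dif t\geq c\min\{1,\beta^2\}$. Each eigenvalue counted in \eqref{Real} contributes at least $cr^{-2\kappa}$. Their number is thus $O(r^{\alpha-\eps+2\kappa})$, which is \eqref{Real}.

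Finally, an eigenvalue with $\Re\lambda_k\leq r-\mu$ and $|\Im\lambda_k|<\mu$ has modulus at most $r$. So
$$
N(r-\mu)-Cr^{\alpha-\kappa}\leq\#\{k:|\lambda_k|\leq r\}\leq N(r),
$$
and the last assertion of (i) follows from \eqref{Weyl}. \qed

\subsection{Case: $s=s_*$}

Let $\eps\in(0,1)$. By Theorem \ref{Riesz},
$$
N(r)\leq N_1(2r)/r\leq C_\eps r^{\alpha+\eps},\qquad r\geq1,
$$
and by \eqref{Lap}, $\Sigma(t)\leq C_\eps t^{-\alpha-\eps}$ for $t\leq1$. On the other hand, \eqref{Low} and \eqref{Vol} give, for small $t$,
$$
ct^{-\alpha}\leq\Sigma(t)\leq N(r)+\e^{-tr/2}\Sigma(t/2).
$$
For $t=r^{\eps-1}$ the last term tends to zero as $r\to\infty$. Hence $N(r)\geq cr^{\alpha(1-\eps)}$ for large $r$. As $\eps$ is arbitrary, (ii) follows. \qed

\end{document}
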